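# Existentially closed II₁ factors have continuum many theories, and tensor products do not preserve elementary equivalence

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $R$ be the hyperfinite II₁ factor and $\mathcal U$ a nonprincipal ultrafilter on $\mathbb N$. A tracial von Neumann algebra is *embeddable* if it embeds in an ultrapower of $R$. We settle two problems.

**Are all existentially closed (e.c.) II₁ factors elementarily equivalent?** It is known that $R$ is e.c. among embeddable factors. It is also known that the infinitely generic factors, a subclass of the e.c. ones, share a single theory [FGHS]. Goldbring and Hart [GH] call the existence of two non-elementarily equivalent e.c. embeddable factors "a major open question". For arbitrary factors, [AGK, Question 6.3.20] asks whether finitely generic and infinitely generic factors are elementarily equivalent. Even the existence of two II₁ factors with the same two-quantifier theory but different theories is listed as open [KE, Problem 45].

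**Do tensor products preserve elementary equivalence?** This question is due to Jekel. Farah and Ghasemi [FG] answered it positively when one algebra is of type I. Peterson [P] showed that *free* products do not preserve elementary equivalence. To my knowledge, the question for tensor products has remained open.

Let SOA be the set of true sentences of second-order arithmetic. A subset of $\mathbb N$ is *analytical* if it is definable in second-order arithmetic without parameters. By Tarski's theorem, SOA is not analytical.

**Theorem A.** *Let $\mathcal K$ be the class of all tracial von Neumann algebras, or the class of embeddable ones. The e.c. factors of $\mathcal K$ have exactly $2^{\aleph_0}$ theories. The theory of the infinitely generic factors of $\mathcal K$ computes SOA.*

**Corollary B.**
1. *$R$ is not an infinitely generic embeddable factor.*
2. *Continuum many pairwise non-elementarily equivalent II₁ factors have the same two-quantifier theory as $R$. In particular, $\mathrm{Th}(R)$ is not $\forall\exists$-axiomatizable.*
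3. *Finitely generic and infinitely generic II₁ factors are not elementarily equivalent.*

**Theorem C.** *Fix a finite simple graph with at least two vertices, and let $\mathcal G$ denote its graph product; tensor and free products are special cases. Let $M_v$ be arbitrary II₁ factors indexed by the vertices.*
1. *The theory of $\mathcal G(M_v^{\mathcal U})$ computes SOA. In particular, $R^{\mathcal U}\bar\otimes R^{\mathcal U}\not\equiv R\bar\otimes R$.*
2. *If each $\mathrm{Th}(M_v)$ is analytical, as for $R$ or $L(\mathbb F_2)$, then the factors $\mathcal G(M'_v)$ with $M'_v\equiv M_v$ separable have $2^{\aleph_0}$ theories.*
3. *With no assumption on the $M_v$, these factors have at least two theories.*

### Method and credit

The idea of using a uniformly definable family comes from Casals-Ruiz, Kazachkov and de la Nuez González [CKN], who recover the core of a graph product of groups from its theory. They build a uniformly definable family of subgroups. A law-like condition forces its members to be small, whatever the parameters, and suitable parameters give the vertex groups. Quantifying over the family and passing to conjugacy classes then gives a parameter-free invariant.

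We build an analogous family in the unitary group of a II₁ factor. Our small groups satisfy the laws $x^3=1$ and $[[x,y],w]=1$. Stability of approximate representations controls arbitrary parameters, as small cancellation and formal solutions do in [CKN]. The conjugacy classes of finite members form a copy of the positive integers. The main step is to show that finiteness is definable.

Definability from spectral gap and quantum expanders appears in [G2, FJP]. Ando and Goldbring [AG] used the multiplicative unitary to define discrete groups in matrix ultraproducts (see also [AT]), and Lemmas 3 and 4 use the same device. The classical precedents for Theorem A concern groups and division rings [Mac, HW].

## 2. Conventions

Embeddings are unital and trace preserving. The symbols $\|\cdot\|$ and $\operatorname{dist}$ refer to the 2-norm. For operators, $[x,y]=xy-yx$. We use two standard facts.

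* **(F1)** For a group $H\le U(N)$, the expectation $E_{H'\cap N}$ is a pointwise limit of averages of the maps $\operatorname{Ad}h$. Hence $\operatorname{dist}(y,H'\cap N)\le\sup_{h\in H}\|[y,h]\|$.
* **(F2)** For a von Neumann subalgebra $B$, every unitary $y$ is within $\sqrt2\operatorname{dist}(y,B)$ of a unitary of $B$. (Use the polar decomposition of $E_B(y)$.)

Formulas are built from traces and 2-norms of $*$-polynomials with algebraic coefficients, using max, min, rational affine combinations, and sup and inf over unitaries. This gives the usual notion of elementary equivalence, since the unitary group is definable and every contraction is an average of two unitaries. We identify $\mathrm{Th}(N)$ with $\{(\sigma,r):r\in\mathbb Q,\ \sigma^N<r\}$, coded as a subset of $\mathbb N$.

A *presentation* of a separable algebra is a set $Z\subseteq\mathbb N$ coding the traces of all words in a generating sequence of unitaries. It provides a *dense sequence* of unitaries $e^{ih}$, where $h$ runs over the self-adjoint polynomials in the generators with coefficients in $\mathbb Q(i)$. The values of any fixed formula on this sequence are arithmetical in $Z$. The theory is uniformly computable from the $\omega$-th jump $Z^{(\omega)}$. In particular, $\mathrm{Th}(R)$ and $\mathrm{Th}(L(\mathbb F_2))$ are analytical. Recall that "$Y=Z^{(\omega)}$" is an arithmetical relation, although $Z^{(\omega)}$ is not arithmetical in $Z$.

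**Lemma 1.** *Let $\mathcal C$ be a set of presentations that is $\Sigma^1_1$ in an analytical set $O$. If the theory of one member computes SOA, then the members have $2^{\aleph_0}$ theories.*

*Proof.* The set of their theories is $\Sigma^1_1(O)$. It has a member that is not analytical, and hence not hyperarithmetical in $O$. By the effective perfect set theorem [Mos, 4F.1], such a set contains a perfect set. ∎

We fix a sufficiently small rational $\varepsilon>0$. Constants in $O(\varepsilon)$ are absolute. Put $\zeta=e^{2\pi i/3}$. For $r<s$, let $\theta_{r,s}$ equal $1$ on $(-\infty,r]$, equal $0$ on $[s,\infty)$, and be affine in between. In Sections 3 and 4, $N$ is any II₁ factor.

## 3. A uniformly definable family of groups

**Lemma 2.** *There is a residually finite group $\Gamma$ with property (T) that contains every countable direct sum of finite groups.*

*Proof.* (Compare [Ka].) Let $A\subseteq\prod_{n\ge1}M_n(\mathbb Z/2)$ be the ring generated by the sequence $s$ of cyclic shifts, its inverse, and $e=(e_{11})_n$. The $n$-th coordinate of $es^me$ is $e_{11}$ if $n\mid m$, and $0$ otherwise. By induction on $m$, the ring contains $e_{11}$ supported in coordinate $m$ alone. Thus $A\supseteq\bigoplus_nM_n(\mathbb Z/2)$.

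The group $\Gamma=EL_3(A)$ lies between $\bigoplus_n SL_{3n}(\mathbb Z/2)$ and $\prod_n SL_{3n}(\mathbb Z/2)$. It has property (T), as does $EL_3$ of every finitely generated unital ring [EJ]. ∎

For $a\in U(N)^k$ put $\partial_a(v)=(\sum_i\|[a_i,v]\|^2)^{1/2}$. Say that $a$ *has a gap in $N$* if
$$\operatorname{dist}(v,a'\cap N)\le\kappa\,\partial_a(v)\qquad(v\in N).$$
Fix integers $k,\kappa$ so that $L(\Gamma)$ and every $M_d(\mathbb C)$ have generating $k$-tuples with a gap in every tracial algebra containing them. For $L(\Gamma)$ this follows from property (T). For matrices, quantum expanders [Ha] give a gap in $M_d$ with $k,\kappa$ independent of $d$, and the inequality extends to $M_d\otimes(M_d'\cap N)$.

For a tuple of unitaries $p=(a,F,W,V,T)$ define
$$\begin{aligned}
\beta(y)&=\sup_v\big(\|[y,v]\|-2\kappa\,\partial_a(v)\big),\\
\gamma(y)&=\|WyW^*-yFyF^*\|+6\|[y,T]\|,\\
\rho_0(y)&=\gamma(y)+23\beta(y),\\
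\rho(x)&=\inf_y\big(\|x-y^*VyV^*\|+2\rho_0(y)\big).
\end{aligned}$$
All four are nonnegative. Let $\operatorname{err}(p)$ be the maximum of $\rho(1)$, $\rho(\zeta)$, and the two quantities
$$\sup_{x,y}\big(\min(\|x-y\|,1-\|x-y\|)-\rho(x)-\rho(y)\big),$$
$$\sup_{x,y}\inf_w\max\big(\rho(w),\ \|xy^*-w\|-\rho(x)-\rho(y)\big).$$
Call $p$ a *code* if $\operatorname{err}(p)<\varepsilon$, and an *exact code* if $\operatorname{err}(p)=0$.

For a code $p$, let $S_p=\{x\in U(N):\rho(x)<2\varepsilon\}$. Any two points of $S_p$ are at distance less than $5\varepsilon$ or more than $1-5\varepsilon$. So closeness is an equivalence relation on $S_p$. For $x,y\in S_p$, the unitary $xy^*$ is within $5\varepsilon$ of a point where $\rho<\varepsilon$. The classes therefore form a group $G_p$, and representatives multiply correctly up to $O(\varepsilon)$. The class $z$ of $\zeta$ is central of order 3.

The formula $\mu(x)=\theta_{\varepsilon,2\varepsilon}(\rho(x))$ vanishes off $S_p$ and equals $1$ somewhere in each class. Hence every first-order formula $\varphi$ of groups with the constant $z$ has a $[0,1]$-valued translation $\varphi^*$. For every code $p$, its value on tuples from $S_p$ is exactly the truth value, $0$ or $1$, of $\varphi$ in $G_p$. To construct it, unnest terms and translate $gh=l$ by $\theta_{1/10,1/5}(\|xy-w\|)$, and similarly $g=h$ and $g=z$. Translate negation by $1-\varphi^*$, conjunction by min, and $\exists g\,\varphi$ by $\sup_x\min(\mu(x),\varphi^*)$.

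### Standard codes

Put $P=(a'\cap N)'\cap N$. Call $p$ *standard with group $G$* if:

* **(S1)** $a$ has a gap in $N$.
* **(S2)** $\gamma$ vanishes on a subgroup $\Lambda\le U(P)$, and $\operatorname{dist}(y,\Lambda)\le\gamma(y)$ for all $y\in U(P)$.
* **(S3)** The map $y\mapsto y^*VyV^*$ sends $\Lambda$ onto a group $G\ni\zeta$, and $\tau$ vanishes on $G\setminus\langle\zeta\rangle$.

**Lemma 3.** *A standard $p$ is an exact code, and $G_p=G$.*

*Proof.* By (S1), $\beta=0$ on $U(P)$. By (F1), $\beta(y)\ge\operatorname{dist}(y,P)$ for every unitary $y$. Since $\gamma$ is 15-Lipschitz, (F2) and (S2) give
$$\operatorname{dist}(y,\Lambda)\le\gamma(y)+16\sqrt2\,\beta(y)\le\rho_0(y).$$
Also $\rho_0$ vanishes on $\Lambda$. The map in (S3) is 2-Lipschitz, so $\rho$ vanishes on $G$ and dominates the distance to $G$. Distinct elements of $G$ are at least $\sqrt2$ apart. Both claims follow. ∎

### Heisenberg groups

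Call $H\ni z$ *Heisenberg* if it has exponent 3 and its centre and commutator subgroup both equal $\langle z\rangle$. Then $H/\langle z\rangle$ is a nondegenerate symplectic space over $\mathbb Z/3$. Half its dimension is the *rank* of $H$, a positive integer or $\infty$.

There is a unique Heisenberg group $E_n$ of finite rank $n$. It embeds, fixing $z$, in every Heisenberg group of rank at least $n$. It has a unique irreducible representation with $z\mapsto\zeta$, of dimension $3^n$.

In a group with a distinguished central element $z$ of order 3, put
$$H_g=\{h:\ h^3=1,\ ghg^{-1}h\in\langle z\rangle\}.$$
A *block* is a pair $b=(p,x)$, where $p$ is a code, $x\in S_p$, and $H_b:=H_{[x]}$ is a Heisenberg subgroup of $G_p$. We apply the words *rank* and *finite* to $b$ through $H_b$. A block is *minimal* if $H_b$ properly contains no Heisenberg subgroup of the form $H_g$. Being Heisenberg and being minimal are first-order conditions on $[x]$. Define
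$$X(p)=\{\text{finite ranks of minimal blocks }(p,x)\}.$$

Let $s=(n_i)$ be a finite or infinite sequence of positive integers. Let $t_i$ be an involutory automorphism of $E_{n_i}$ that fixes $z$ and inverts $E_{n_i}/\langle z\rangle$. Put
$$D_s=\langle z\rangle\times\bigoplus_i(E_{n_i}\rtimes\langle t_i\rangle),$$
and let $G_s$ be the quotient that identifies all copies of $z$. If $g\in G_s$ maps to $\prod_{i\in J}t_i$ in $\bigoplus_i\langle t_i\rangle$, then $H_g$ is generated by $z$ and the $E_{n_i}$ with $i\in J$. So if $(G_p,z)\cong(G_s,z)$, then $X(p)$ is the set of entries of $s$.

Let $\pi_s$ be the representation of $G_s$, and hence of $D_s$, on the $\zeta$-eigenspace of $z$ in $\ell^2(G_s)$. It generates a hyperfinite corner $A_s$ of $L(G_s)$. Its normalized trace vanishes on $G_s\setminus\langle z\rangle$.

**Lemma 4.** *For finite $s$, every II₁ factor contains a standard code $p_s$ with group $\pi_s(G_s)\cong G_s$, for which $a$ generates a full matrix algebra.*

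*Proof.* Let $d=|G_s|$, identify $M_d$ with $B(\ell^2G_s)$, and embed $M_d\otimes M_d\otimes A_s$ in $N$. Let $a$ be the chosen tuple in the first leg, so that $P$ is that leg. Let $F$ flip the first two legs, and put
$$W=\sum_ge_{gg}\otimes\lambda_g\otimes1,\qquad V=\sum_ge_{gg}\otimes1\otimes\pi_s(g),\qquad T=1.$$
Write $y\in U(P)$ as $\sum_gy_g$ with $y_g\in\ell^\infty(G_s)\lambda_g$. Then $WyW^*=\sum_gy_g\otimes\lambda_g$, so
$$\|WyW^*-yFyF^*\|^2=\sum_g\|y_g\|^2\,\|\lambda_g-y\|^2.\tag{1}$$
Since $\sum_g\|y_g\|^2=1$, (S2) holds with $\Lambda=\lambda(G_s)$. Finally, $\lambda_g^*V\lambda_gV^*=1\otimes1\otimes\pi_s(g)$. ∎

## 4. Interpreting arithmetic

Put $\operatorname{wt}(p)=\theta_{0,\varepsilon}(\operatorname{err}(p))$. For $b=(p,x)$, let $\operatorname{wt}(b)$ be the minimum of $\operatorname{wt}(p)$, $\mu(x)$, and the translation of "$H_{[x]}$ is Heisenberg". These weights are positive only on codes and blocks, respectively. By Lemma 4, there are blocks of weight 1 of every finite rank.

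Let $S_b\subseteq S_p$ be the union of the classes in $H_b$. The minimum of $\mu$ and the translation of membership in $H_b$ is a formula $\mu_b$. It vanishes off $S_b$ and equals $1$ somewhere in each class of $S_b$. If $f$ is $[0,1]$-valued with an absolute Lipschitz constant, then
$$\sup_y\min(\mu_b(y),f(y))=\sup_{S_b}f+O(\varepsilon).$$
The same applies to infima. Thus formulas can quantify over $S_b$ with error $O(\varepsilon)$.

The next lemma is a version of the stability theorems of [GoH, DOT].

**Lemma 5.** *Let $E_n\le H_b$, and choose representatives $f:E_n\to S_b$. There is a representation $\pi:E_n\to U(N)$ with $\pi(z)=\zeta$ and $\max_g\|f(g)-\pi(g)\|=O(\varepsilon)$.*

*Proof.* Change $f$ by $O(\varepsilon)$ so that $f(zh)=\zeta f(h)$. Put $\delta=\max_{g,h}\|f(g)f(h)-f(gh)\|=O(\varepsilon)$. Work with matrices over $N$, with the unnormalized trace $\operatorname{Tr}$ and its 2-norm. The column
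$$v=\big(|E_n|^{-1/2}f(h^{-1})\big)_{h\in E_n}$$
satisfies $v^*v=1$, $\lambda_zv=\zeta v$, and $\|\lambda_gv-vf(g)\|\le\delta$.

Let $c$ be the spectral projection of $\lambda_z$ for $\zeta$. The elements $\lambda_gc$ span a full matrix algebra, so their commutant $Q$ in $c(B(\ell^2E_n)\otimes N)c$ is a II₁ factor. Put $e=vv^*\le c$, and let $\bar e\in Q$ be the average of the $\lambda_ge\lambda_g^*$. Then $0\le\bar e\le c$, $\operatorname{Tr}\bar e=1$, and $\|e-\bar e\|\le2\delta$.

Choose a projection $q\in Q$ of trace 1 with $1_{(t,1]}(\bar e)\le q\le1_{[t,1]}(\bar e)$ for some $t$. Since $(q-\bar e)(\bar e-t)\ge0$,
$$\operatorname{Tr}(qe)=\operatorname{Tr}(q\bar e)\ge\operatorname{Tr}(\bar e^2)=1-\|e-\bar e\|^2\ge1-4\delta^2.$$
Write $qv=w|qv|$ with $w^*w=1$ and $ww^*=q$. Then
$$\|w-v\|^2=2-2\tau(|qv|)\le2-2\operatorname{Tr}(qe)\le8\delta^2.$$
The representation $\pi(g)=w^*\lambda_gw$ is therefore within $7\delta$ of $f$. ∎

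For blocks $b,b'$ put
$$d(b,b')=\inf_u\sup_{x\in S_b}\min\big(1,\operatorname{dist}(uxu^*,S_{b'})\big).$$
There is a $[0,1]$-valued formula $\operatorname{Le}(b,b')$ that equals $1$ when $d\le1/100$ and $0$ when $d\ge1/10$.

**Lemma 6.** *If at least one of $b,b'$ is finite, then $\operatorname{Le}(b,b')$ is the truth value of $\operatorname{rk}b\le\operatorname{rk}b'$.*

*Proof.* Suppose $n=\operatorname{rk}b\le\operatorname{rk}b'$. Apply Lemma 5 to $H_b$ and to a copy of $E_n$ in $H_{b'}$. The resulting representations extend to unital embeddings of $M_{3^n}$, so they are unitarily conjugate. Thus $d=O(\varepsilon)$.

Conversely, if $d<1/3$, conjugation by some unitary induces an injection from the classes of $S_b$ to those of $S_{b'}$. ∎

### Two tests for finiteness

For a block $b$ and a unitary $u$, consider the following quantities, truncated at 1:
$$c(u)=\sup_{x\in S_b}\min_j\|uxu^*-\zeta^jx\|,\qquad o(u)=\inf_{y\in S_b}\sup_{x\in S_b}\|uxu^*-yxy^*\|.$$
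Choose $[0,1]$-valued formulas $\alpha,\alpha'$ such that

* $\alpha=1$ if $c(u)\le1/100$, and $\alpha=0$ if $c(u)\ge1/10$;
* $\alpha'=0$ if $o(u)\le1/5$, and $\alpha'=1$ if $o(u)\ge1/2$.

Define
$$\Phi_1(b)=1-\sup_u\min(\alpha,\alpha'),$$
$$\Phi_2(b)=\inf_{b',b''}\max\big(1-\operatorname{wt}(b'),\,1-\operatorname{wt}(b''),\,\operatorname{Le}(b,b'),\,\operatorname{Le}(b',b''),\,\operatorname{Le}(b'',b')\big),$$
and $\Phi=\min(\Phi_1,\Phi_2)$. The first test says that every character of $H_b$ implemented by a unitary is implemented inside $H_b$. The second says that $H_b$ is conjugate into each member of every incomparable pair.

**Lemma 7.** *If $b$ is finite, then $\Phi(b)=1$.*

*Proof.* Suppose $c(u)<1/10$. Distinct cube roots of unity are $\sqrt3$ apart. So the scalar $\zeta^j$ attached to $x$ depends only on its class, and defines a homomorphism $\chi:H_b\to\langle\zeta\rangle\cong\langle z\rangle$. By nondegeneracy and finiteness, some $g\in H_b$ satisfies $ghg^{-1}=\chi(h)h$ for all $h$. Hence $o(u)\le1/10+O(\varepsilon)$, and $\Phi_1(b)=1$.

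For $\Phi_2$, use Lemma 6. If $b'$ is infinite, then $\operatorname{Le}(b,b')=1$. If $b'$ is finite, it is comparable with $b''$. ∎

Say that $N$ *detects finiteness* if $\Phi(b)=0$ for every infinite block. Say that $N$ *codes* $X$ if $X=X(p)$ for some exact code $p$.

**Proposition 8.** *There is a computable translation $\psi\mapsto\psi^\dagger$ of formulas of second-order arithmetic over the positive integers with the following properties. Suppose $N$ detects finiteness. Let finite blocks stand for their ranks, and let codes $p$ stand for $X(p)$.*

*(a) If $N$ codes every computable set, then $\psi^\dagger$ gives the truth value of $\psi$ whenever $\psi$ has no set quantifiers.*

*(b) If $N$ codes every set, this holds for all $\psi$. Consequently $\mathrm{Th}(N)$ computes SOA.*

*Proof.* Translate equality by $\operatorname{Eq}(b,b')=\min(\operatorname{Le}(b,b'),\operatorname{Le}(b',b))$. Translate $\operatorname{rk}b\in X(p)$ by
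$$\sup_x\min\big(\mu(x),\ \varphi^*(x),\ \operatorname{Eq}(b,(p,x))\big),$$
where $\varphi$ expresses that $(p,x)$ is a minimal block. Both translations are correct by Lemma 6.

We have $n_1+n_2=n_3$ exactly when there are blocks $(p,x_i)$ of ranks $n_i$, over one code, such that the first two groups commute and their product is the third. Express this by a supremum over $p,x_1,x_2,x_3$, using the block weights, Eq, and the translation of this group-theoretic condition. When the equation holds, Lemma 4 with $s=(n_1,n_2)$ supplies witnesses of weight 1.

Translate connectives as before, and quantifiers by
$$(\exists n\,\psi)^\dagger=\sup_b\min(\operatorname{wt}(b),\Phi(b),\psi^\dagger),\qquad(\exists X\,\psi)^\dagger=\sup_p\min(\operatorname{wt}(p),\psi^\dagger).$$
Number quantifiers are correct: only finite blocks contribute, and every finite rank contributes with weight 1. Under the hypothesis of (b), set quantifiers are correct for the same reason.

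It remains to treat multiplication, which is first-order definable from addition and divisibility [Ro]. We have $m\mid n$ exactly when every set containing $m$ and closed under adding $m$ contains $n$. The translation of this statement is already correct under (a). Indeed, every code gives a set, and the counterexample $\{m,2m,\dots\}$ has an exact code. ∎

## 5. Existentially closed factors

Let $\mathcal K$ be as in Theorem A. It is closed under subalgebras, ultraproducts, completed unions of chains, and tensor products, and it contains the matrix algebras. A member $N$ is *e.c.* if $\sup_y\varphi(c,y)$ has the same value in $N$ and in all its extensions in $\mathcal K$, for every quantifier-free $\varphi$ and tuple $c$ from $N$.

We use these facts from [FGHS]. The e.c. members are II₁ factors. Every member embeds in an infinitely generic one. Infinitely generic members are e.c. and pairwise elementarily equivalent, and embeddings between them are elementary.

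A *condition* $\Sigma$ requires the traces of finitely many words in unitary variables to lie in given open discs with rational data. There are countably many conditions. A member $N$ is e.c. exactly when the following holds for all quantifier-free $\varphi$ and rational $r$.

> $(*)$ If $\sup_y\varphi(c,y)<r$ in $N$, then there are a tuple $w$ in $N$ and a condition $\Sigma$ satisfied by $(c,w)$ such that $\Sigma(x,w')$ implies $\sup_y\varphi(x,y)<r$ throughout $\mathcal K$.

Sufficiency is clear. For necessity, suppose no such condition exists. Choose a counterexample for each condition satisfied by some $(c,w)$. An ultraproduct of these counterexamples is an extension of $N$ in which the supremum is at least $r$. By continuity, it suffices in $(*)$ to consider $c$ and $w$ from a dense set.

**Lemma 9.** *Let $N$ be e.c. Then $G_p$ is countable for every code $p$. If $a$ has a gap, then $(a'\cap N)'\cap N$ is separable.*

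*Proof.* Fix any $a$ and a rational $\eta>0$. For each unitary $y$ with $\beta(y)<\eta$, use $(*)$ to choose a condition satisfied by some $(y,a,w)$ that implies this inequality throughout $\mathcal K$.

Suppose $y_1,y_2$ receive the same condition. Discs are convex, so the condition holds in $M_2(N)$ for
$$y_1\oplus y_2,\qquad a\oplus a,\qquad w_1\oplus w_2.$$
The matrix $v=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ commutes with $a\oplus a$. Therefore
$$\|y_1-y_2\|=\|[y_1\oplus y_2,v]\|\le\beta(y_1\oplus y_2)<\eta.$$
Thus $\{\beta<\eta\}$ is a countable union of sets of diameter at most $\eta$.

If $a$ has a gap, $\beta$ vanishes on the unitaries of the bicommutant, which is therefore separable. If $p$ is a code, each $x\in S_p$ is within $2\varepsilon$ of some $y^*VyV^*$ with $\beta(y)<\varepsilon$. So $S_p$ is covered by countably many sets of diameter at most $6\varepsilon$, and has countably many classes. ∎

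Choose an increasing chain $(N_\xi)_{\xi<\omega_1}$ of infinitely generic members with $N_\xi\subseteq N_\xi^{\mathcal U}\subseteq N_{\xi+1}$. Its union $N$ is e.c. and is an elementary extension of $N_0$. It contains $R^{\mathcal U}$. Every countable subset lies in some $N_\xi$, which gives the following property.

> **(Sat)** For every separable $C\subseteq N$ and unitaries $u_m\in N$, there is a unitary $u\in N$ whose joint moments with $C$ are the $\mathcal U$-limits of those of the $u_m$.

**Lemma 10.** *This $N$ detects finiteness.*

*Proof.* Let $b$ be infinite. By Lemma 9, $H_b/\langle z\rangle$ has countably infinite dimension, so its dual is uncountable. Choose a character $\chi:H_b\to\langle z\rangle$ that is not of the form $h\mapsto ghg^{-1}h^{-1}$ with $g\in H_b$.

On every finite subset, $\chi$ does have this form, by nondegeneracy. Choose elements $g_m$ implementing it on finite sets increasing to $H_b$. Fix representatives $x_h\in S_b$, and apply (Sat) to the $x_{g_m}$. We obtain $u$ with
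$$\|ux_hu^*-\chi(h)x_h\|=O(\varepsilon)\qquad(h\in H_b).$$
So $c(u)=O(\varepsilon)$. For every $y\in S_b$, some $h$ satisfies $\|ux_hu^*-yx_hy^*\|\ge\sqrt3-O(\varepsilon)$. So $o(u)=1$, and $\Phi_1(b)=0$. ∎

**Lemma 11.** *This $N$ codes every set.*

*Proof.* Let $s$ enumerate the set, and embed $D=D_s$ in $\Gamma$ by Lemma 2. Since $\Gamma$ is residually finite, the separable algebra
$$L(\Gamma)\bar\otimes L(D)\bar\otimes A_s$$
embeds in $R^{\mathcal U}\subseteq N$. Let $a$ be the chosen generating tuple of the first leg, so that (S1) holds. Its bicommutant $P$ is separable by Lemma 9. Put $B=L(D)\subseteq L(\Gamma)\subseteq P$. As $D$ is locally finite, $B$ is generated by an increasing sequence of finite-dimensional algebras $B_m$.

Each of the assignments
$$\lambda_g\mapsto1\otimes\lambda_g\otimes1,\qquad\lambda_g\mapsto\lambda_g\otimes\lambda_g\otimes1,\qquad\lambda_g\mapsto\lambda_g\otimes1\otimes\pi_s(g)$$
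defines a trace-preserving embedding of $B$. On each $B_m$ it is implemented by a unitary of the factor $N$. By (Sat), the three embeddings are implemented on $B$ by unitaries $F,W,V$, respectively.

To construct $T$, let $(y_i)$ be dense in $U(P)$. We have $(B_m'\cap N)'\cap N=B_m$. By (F1), there are $u_1,\dots,u_r\in U(B_m'\cap N)$ such that $\frac1r\sum_ju_jy_iu_j^*$ is within $1/m$ of $B_m$ for all $i\le m$. The unitary $T_m=\operatorname{diag}(u_1,\dots,u_r)\in M_r(N)$ commutes with $B_m$. By convexity,
$$\|[y_i,T_m]\|\ge\operatorname{dist}(y_i,B)-1/m\qquad(i\le m).$$
Since $N$ is e.c., these requirements can be met within $1/m$ in $N$. By (Sat), there is a unitary $T\in B'\cap N$ with $\|[y,T]\|\ge\operatorname{dist}(y,B)$ for all $y\in U(P)$.

Put $\Lambda=\lambda(D)$. Identity (1) holds for $y\in U(B)$, with $y_g\in\mathbb C\lambda_g$. The function $\|WyW^*-yFyF^*\|$ is 3-Lipschitz. So for $y\in U(P)$, (F2) gives
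$$\operatorname{dist}(y,\Lambda)\le\|WyW^*-yFyF^*\|+4\sqrt2\operatorname{dist}(y,B)\le\gamma(y).$$
Also $\gamma$ vanishes on $\Lambda$. Thus $(a,F,W,V,T)$ is standard with group $\pi_s(G_s)$. ∎

**Proof of Theorem A.** By Lemmas 10 and 11 and Proposition 8, $\mathrm{Th}(N)$ computes SOA. This is the theory of the infinitely generic members.

Let $O$ be the set of triples $(\Sigma,\varphi,r)$ for which the implication in $(*)$ holds throughout $\mathcal K$. The implication can be tested on separable members. Membership in $\mathcal K$ is an arithmetical property of a presentation; in the embeddable case it says that matrix microstates exist. Hence $O$ is analytical.

By $(*)$, the presentations of e.c. members form a set arithmetical in $O$. A separable elementary submodel of $N$ satisfies $(*)$, so it has a presentation in this set. Lemma 1 gives $2^{\aleph_0}$ theories, which is the maximum possible. ∎

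**Proof of Corollary B.** (1) $\mathrm{Th}(R)$ is analytical, so it does not compute SOA.

(2) Let $M,M'$ be e.c. in $\mathcal K$. Since $M'$ is e.c. in $M\bar\otimes M'$, the factor $M$ embeds in an ultrapower of $M'$. Since $M$ is e.c., $\sigma^M\le\sigma^{M'}$ for every $\sup\inf$ sentence $\sigma$. By symmetry, the two-quantifier theories agree. Now apply Theorem A to the embeddable class, in which $R$ is e.c.

(3) The value of a sentence in finitely generic factors is its unique enforceable value in the model-building game [G1]. Strategies and plays in that game are coded by subsets of $\mathbb N$. So the finitely generic theory is analytical, and does not compute SOA. ∎

## 6. Tensor products and graph products

The tracial graph product $\mathcal G(M_v)$ is generated by the $M_v$. Adjacent vertex algebras commute, and reduced products of trace-zero letters have trace zero. A graph product of II₁ factors is a II₁ factor [CF]. We need two further facts.

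**(G1)** By repeated centring, the trace of a product of letters is a universal linear combination of products of traces of one-vertex subwords. Each letter occurs exactly once in each term.

It follows that subalgebras of the $M_v$ generate their own graph product, and that $\mathcal G(M_v^{\mathcal U})\subseteq\mathcal G(M_v)^{\mathcal U}$. It also follows that $\mathcal G(M_v)$ has a presentation uniformly arithmetical in presentations of the $M_v$.

**(G2)** Let $L_v$ be the factor generated by the neighbours of $v$. If $Q\subseteq M_v$ is diffuse, then
$$(Q\cup L_v)'\cap\mathcal G(M_w)=Q'\cap M_v.$$

Indeed, the graph product is the amalgam over $L_v$ of $M_v\bar\otimes L_v$ and the algebra generated by the other vertices [CF]. No corner of $Q$ intertwines into $L_v$ inside $M_v\bar\otimes L_v$. By [IPP, Theorem 1.1], the relative commutant of $Q$ therefore lies in $M_v\bar\otimes L_v$.

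**Lemma 12.** *Let $p_m$ be codes in $M_v$ given by Lemma 4, and put $p=(p_m)\in M_v^{\mathcal U}$. Suppose that $M'_w\preceq M_w^{\mathcal U}$ for all vertices $w$, and that $p$ lies in $M'_v$. Then $p$ is standard in $N=\mathcal G(M'_w)$. Its group lies in $M'_v$ and is an elementary subgroup of $\prod_{\mathcal U}G_{p_m}$.*

*Proof.* The gap holds coordinatewise in $\mathcal G(M_w)$, and hence in its ultrapower. By (F1), it holds in every subalgebra containing $a$.

In both $M_v^{\mathcal U}$ and $\mathcal G(M_w)^{\mathcal U}$, the gap shows that the commutant of $a$ is the ultraproduct of the coordinate commutants. The bicommutant is then the ultraproduct $P$ of the matrix algebras generated by the $a_m$. Conditions (S2) and (S3) hold coordinatewise. So $p$ is standard in $M_v^{\mathcal U}$, with group $G=\prod_{\mathcal U}G_{p_m}$.

The formulas $\partial_a$ and $\rho_0$ bound the distance to their zero sets, up to constants. These zero sets are therefore definable. Suprema and infima over them of formulas with parameters in $M'_v$ are unchanged on passing to $M'_v$ [BBHU, §9]. This has three consequences.

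* The bicommutant of $a$ in $M'_v$ is $P\cap M'_v$.
* The algebra $Q=a'\cap M'_v$ contains unitaries whose spectral measures tend to Haar measure, so it is diffuse.
* Conditions (S2) and (S3) hold in $M'_v$, with $\Lambda\cap M'_v$ and $G\cap M'_v$.

The translations $\varphi^*$ show that $G\cap M'_v\preceq G$.

By (G2), the bicommutant of $a$ in $N$ is contained in $Q'\cap M'_v=P\cap M'_v$. The reverse inclusion holds because $P$ commutes with $a'\cap\mathcal G(M_w)^{\mathcal U}$. So the bicommutant is unchanged, and (S2) and (S3) persist in $N$. ∎

**Lemma 13.** *Suppose that two distinct vertex algebras of $N$ contain codes as in Lemma 12 that have infinite blocks. Then $N$ detects finiteness.*

*Proof.* Choose such blocks $b_1,b_2$ of weight 1, with groups $H_1\subseteq M'_1$ and $H_2\subseteq M'_2$. We claim that no infinite block $b$ has both $\operatorname{Le}(b,b_1)>0$ and $\operatorname{Le}(b,b_2)>0$.

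Otherwise, choose pairwise inequivalent $x_n\in S_b$. There are unitaries $u_1,u_2$ and elements $h_n\in H_1$, $k_n\in H_2$ with
$$\|u_1x_nu_1^*-h_n\|<1/8,\qquad\|u_2x_nu_2^*-k_n\|<1/8.$$
The $h_n$ are distinct, so they tend weakly to zero by (S3). With $u=u_2u_1^*$, we have $\operatorname{Re}\tau(k_n^*uh_nu^*)>1/2$.

However, $\tau(k_n^*yh_ny')\to0$ for all $y,y'\in N$. If $y,y'$ are products of letters, (G1) writes this trace as a fixed finite sum $\sum_j\tau(h_nc_j)\tau(k_n^*d_j)$, which tends to zero. The general case follows by 2-norm approximation. This contradiction proves the claim.

Since $\operatorname{Le}(b_i,b_i)=1$, the claim gives $\operatorname{Le}(b_1,b_2)=\operatorname{Le}(b_2,b_1)=0$. Given an infinite block $b$, order the pair $b_1,b_2$ as $b',b''$ so that $\operatorname{Le}(b,b')=0$. This witnesses $\Phi_2(b)=0$. ∎

**Proof of Theorem C.** (1) Let $N=\mathcal G(M_v^{\mathcal U})$. In Lemma 12, the codes $p_m=p_{(m)}$ give an infinite block at each vertex. So $N$ detects finiteness.

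Given a set $X$, let $s_m$ enumerate $X\cap[1,m]$, and put $p=(p_{s_m})$. For fixed $n$, the statement $n\in X(p)$ is a first-order property of $G_p$. By Lemma 12 and Łoś's theorem, $X(p)=X$. Proposition 8(b) now applies. The last assertion follows because $R\bar\otimes R\cong R$ has analytical theory.

(2) Apply the Löwenheim–Skolem theorem alternately to $N$ and to its vertex algebras, and take completed unions. This gives separable $M'_v\preceq M_v^{\mathcal U}$ with $\mathcal G(M'_v)\preceq N$. The presentations of graph products built from presentations of models of the $\mathrm{Th}(M_v)$ form a $\Sigma^1_1$ set relative to those theories. Apply Lemma 1.

(3) We may assume that the $M_v$ are separable. Consider the sentence
$$\sigma=(\forall X\,\exists Y\ \ Y=X^{(\omega)})^\dagger.$$
It has value 1 in $N$, and hence in the separable graph product constructed in (2). That construction did not use the hypothesis of (2). We now build a graph product in which $\sigma$ has value 0.

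Enumerate a countable dense subgroup of each $U(M_v)$. In each $M_v$, fix the codes $p_s$ for all finite $s$. Choose a set $Z$ of positive integers that uniformly computes:

* the operations of these dense subgroups;
* the values of all formulas on them, to any precision;
* approximations from them, to any precision, of each $p_s$ and each element of its group.

A diagonal argument gives an infinite set $C$, arithmetical in $Z$, along which every bounded $Z$-computable real sequence converges. Let $\mathcal V\ni C$ be a nonprincipal ultrafilter. Let $M''_v\subseteq M_v^{\mathcal V}$ be generated by the $Z$-computable sequences from the dense subgroup.

Using $Z$, we can search coordinatewise for a witness within $1/m$ of any infimum. Applied to the distance from a polynomial to the unitary group, this shows that the $Z$-computable sequences are dense in $U(M''_v)$. Applied to arbitrary formulas, it verifies the Tarski–Vaught test. So $M''_v\preceq M_v^{\mathcal V}$.

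Put $N''=\mathcal G(M''_v)$. By the choice of $C$ and by (G1), it has a presentation arithmetical in $Z$. The sequences used in (1) have $Z$-computable representatives whenever $X$ is $Z$-computable. By Lemmas 12 and 13, $N''$ detects finiteness and codes every $Z$-computable set, including $Z$.

Suppose $\sigma^{N''}>0$. Evaluate the outer quantifier at an exact code for $Z$. By continuity, the inner supremum has a witness $p$ of positive value whose entries come from the dense sequence of our presentation. By Proposition 8(a), $p$ is a code and $X(p)=Z^{(\omega)}$.

Each class of $S_p$ is open, so it meets the dense sequence. Thus $G_p$ has a multiplication table arithmetical in $Z$. The set $X(p)$ is arithmetical in that table, and hence in $Z$. This contradicts $X(p)=Z^{(\omega)}$. Therefore $\sigma^{N''}=0$. ∎
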